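\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\title{Every Spin Six-Manifold is a Connected Summand of a Complex Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\it We prove that for every closed spin $6$-manifold $M$, with arbitrary fundamental group, there is a closed simply connected manifold $M'$ such that $M\#M'$ is a complex manifold. The construction starts from almost complex structures of twistor type $\mathbb J_f$, where $f$ is holomorphic and of large degree on the fibres.}

\section*{Introduction}

Let $Z$ be the twistor space of an oriented Riemannian $4$-manifold. Deschamps \cite{Des} attaches an almost complex structure $\mathbb J_f$ to each fibre-preserving map $f:Z\to Z$. He shows that integrability forces $f$ to be holomorphic on the fibres, and finds the remaining curvature conditions for several choices of $f$. Over certain flat manifolds he obtains, following LeBrun \cite{LeB}, infinitely many complex structures by letting the degree of $f$ grow.

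Behind these constructions lies the question of which closed $6$-manifolds are complex. Yau's Problem 52 \cite{Yau} predicts that all almost complex ones are. Taubes \cite{Tau} proved that a closed oriented $4$-manifold becomes anti-selfdual after enough connected sums with $\overline{\C P^2}$. Its twistor space is then complex, so there is no restriction on the fundamental group of a complex threefold. Complex structures have recently been found on $S^6$ \cite{AC,Eng,Via} and $S^2\times S^4$ \cite{LLZ}, and the problem has been solved for open manifolds \cite{Open}. The compact examples are topologically special, however. To our knowledge, none in the literature has $T^6\#T^6$ or a real hyperbolic manifold as a connected summand.

We prove the analogue of Taubes's theorem for complex structures.

\st{Theorem 1.} {\it Let $M$ be a closed connected spin $6$-manifold. There is a closed simply connected $6$-manifold $M'$ such that $M\#M'$ admits a complex structure.}

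\medskip
Thus the complement of a ball in $M$ embeds in a compact complex threefold with the same fundamental group. The corresponding statement in dimension $4$ is false, since no compact complex surface has the fundamental group of a closed real hyperbolic $4$-manifold \cite{CT}. For conformally flat structures on spin $4$-manifolds, Kapovich \cite{Kap} proved a similar result without control of $\pi_1(M')$. Theorem 1 does not settle Yau's problem: $M'$ is large, we do not identify it, and the proof uses the spin hypothesis.

The proof consists of Theorems A to E, one in each of the sections with these labels. Section A fibres a connected sum $M\#M_0$ over $\PP$. Section B constructs a complex structure outside a tube around one section, and extends it over the tube as a structure of type $\mathbb J_f$. Section C shows that the outer part carries no deformation obstruction. Section D constructs rational threefolds that can be inserted along rational curves. In section E many of them are inserted in the tube, and they cancel the Nijenhuis tensor. Section F gives examples.

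Section B combines the pull-back construction of \cite{LeB,Des} with the idea of making sections flexible by attaching rational curves \cite{KMM}; compare also \cite{Via}. Cancelling an error by many small insertions is Taubes's idea, and gluing threefolds along ruled surfaces is that of Donaldson and Friedman \cite{DF}.

\subsection*{Notation}

We write $\Theta$ for the complex tangent bundle and $\mathcal E=\Omega^1\otimes K$ for its Serre dual.

A {\it Lefschetz fibration} is a map $\zeta:X\to\PP$ from a closed oriented $6$-manifold, with connected fibres and finitely many critical points, the {\it nodes}. These have distinct values and the oriented local model $z^2-xy$. We write $F$ for a regular fibre and $T=\ker d\zeta$, which is a bundle off the nodes. A {\it vertical $SU(2)$-structure} is an $SU(2)$-structure on $T$ which, near the nodes, is given by the holomorphic volume form $dx\,dy\,dz/d\zeta$. It amounts to a nowhere zero positive spinor of $T$.

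Let $H_r\subset\R^4$ be the closed ball of radius $r$. If $\R^4\times\PP\subset X$ is a product neighbourhood of a section, we put $X_r=X\setminus(H_r\times\PP)$.

An almost complex structure on $H_r\times\PP$ is {\it of type $\mathbb J_f$} if it equals $f(b,\zeta)\oplus i$, where $f(b,\zeta)$ is a complex structure on $\R^4$ depending holomorphically on $\zeta$. This means that $N_b=(\R^4\times\PP,f(b,\cdot))$ is a holomorphic vector bundle whose constant sections are holomorphic. No metric condition is imposed. The total space of $N_b$ is the {\it frozen model} at $b$.

A bundle $\OO(a)\oplus\OO(a+k)$ with $k\ge0$ is {\it large} if $a\ge a(k)$, where $a(k)\ge1$ is given by Theorem D.

\subsection*{A) A Lefschetz fibration}

\st{Theorem A.} {\it There is a closed simply connected $M_0$ such that $M\#M_0$ has a Lefschetz fibration with a vertical $SU(2)$-structure and with a section contained in the summand $M_0$.}

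\medskip
We use the following result, which rests on \cite{HH,GP,BHH}.

\st{Proposition \cite{Bre}.} {\it A closed stably complex $6$-manifold is a union $W_+\cup\overline{W_-}$ of two Weinstein domains along their common contact boundary, compatibly with its stable complex structure. They can be chosen to have Lefschetz fibrations over the disc, with the same Weinstein fibre $U$, inducing the same open book on the boundary.}

\medskip
Apply it to an $SU(3)$-structure on $M$. Both fibrations get vertical $SU(2)$-structures, and these agree on the boundary. Gluing the two mapping tori gives a fibration over $S^2$ with fibre $U$, and $M$ is its union with $\partial U\times D^3$. The nodes of $\overline{W_-}$ become positive after conjugating their charts. Conjugation changes the model $SU(2)$-structure by a constant rotation, which a homotopy undoes.

Removing the part over a small regular disc, we obtain
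\begin{equation}\label{eq:W}
M=W\cup(U\times D^2).
\end{equation}
Here $W$ fibres over a disc, with nodes, and is trivialised along its whole boundary. It has a vertical $SU(2)$-structure whose boundary value extends over $U\times D^2$. The manifold $U$ has handles of index at most $2$.

\st{Lemma 1.} {\it Let $V$ be a connected spin $4$-manifold and $y\in\pi_2V$. Some $V\#k(S^2\times S^2)$ contains embedded spheres $R_i$ of square $-2$, each meeting some sphere transversally once, which generate the $\Z[\pi_1V]$-module spanned by $y$ and the classes $a_j,b_j$ of the new summands.}

\st{Proof.} Represent $y$ by an immersed sphere and remove each double point with one new summand. The resulting embedded sphere has even square $2l$. Tube it to a sphere of class $a_1-(l+1)b_1$ in a further summand. Complete the list with spheres of classes $a_i-b_i$ and $a_i-b_i+a_j$, $i\ne j$, taking $k\ge2$. \qed

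\st{Proof of Theorem A.} Let $\pi=\pi_1M$. Let $P$ be obtained from $M\vee S^2$ by attaching cells of dimension at least $4$ to kill $\pi_i$ for $i\ge3$. Then $\pi_2P=\pi_2M\oplus\Z[\pi]x$, where $x$ is the class of $S^2$. Let $\epsilon\in H^2(P;\Z)$ be $1$ on $x$ and $0$ on $M$.

Consider a spin Lefschetz fibration $X$, a map $g:X\to P$ and a positive spinor $s$ of $T$, standard near the nodes. Call them {\it admissible} if:
\begin{itemize}
\item $g^*\epsilon$ vanishes on $F$;
\item the zero set of $s$ is a nonempty finite union of sections, which $g$ maps to spheres freely homotopic to $x$;
\item near each of these, $(X,s)$ is the product of $\PP$ with a nondegenerate zero.
\end{itemize}
Since there is a section, $\pi_1F=\pi_1X$, and the group $\pi_2X$ is generated by $\pi_2F$ and that section. Two operations preserve admissibility and the class of $(X,g)$ in $\Omega_6^{\rm spin}(P)$.

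\smallskip
(a) {\it Fibrewise surgery.} Let $S^k\times\PP\subset X$, $k\in\{0,1\}$, be an embedding over $\PP$ which avoids the zeros of $s$. Suppose that its sections are mapped to the free homotopy class of $x$, and that $g$ extends over $D^{k+1}\times\PP$. For $k=1$ the extension exists whenever $g(S^1)$ is null-homotopic, because $\pi_3P=0$. It can be altered by any element of $\pi_2P$, and we choose it so that $g^*\epsilon$ stays zero on the fibre.

Frame the normal bundle so that the spin structure extends, and do surgery in every fibre. The only obstruction to making $s$ independent of $\zeta$ near $S^k\times\PP$ is, for $k=1$, the degree of a map $S^1\times\PP\to S^3$. We remove it by changing the framing by a map to ${\rm Spin}(3)$. Then $s$ extends over the new piece with product zeros.

A small circle parallel to a zero section gives a {\it stabilisation} $F\#(S^2\times S^2)$. One new sphere maps to zero and the other to any chosen element of $\ker\epsilon$. We choose zero unless we say otherwise.

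\smallskip
(b) {\it Conifold transition.} Let $R$ be a sphere of square $-2$ in a regular fibre, avoiding the zeros of $s$, with $g(R)$ null-homotopic. A neighbourhood of $R$ is diffeomorphic, over the base, to a neighbourhood of the exceptional curve in a small resolution of $xy=z^2-\zeta^2$. As $\pi_2S^3=0$, we may take $s$ there to be the holomorphic structure. Replace the resolution by the smoothing $xy=z^2-\zeta^2+c$. This is a surgery on $R$ in $X$. It leaves $F$ unchanged and creates two nodes with vanishing cycle $R$.

\smallskip
These operations give an extension principle.

\smallskip
$(*)$ {\it Let the fibration be trivial over a disc $\Delta$, and let $V$ be the fibre or a connected open part of it. Suppose given over $\partial\Delta$ a family of paths in $V$ with fixed ends, whose class $y\in\pi_2V$ is killed by $g$. After stabilising $V$ and making transitions over $\Delta$, the family extends over $\Delta$.}

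\smallskip
Indeed, apply (b) to the spheres $R_i$ of Lemma 1, in distinct fibres. A generic constant path misses them, so it still defines a family over $\Delta$. By obstruction theory over the complement of the critical values, the given family extends if $y\in\sum(\tau_i-1)\pi_2V$, where the $\tau_i$ are the monodromies. By the Picard--Lefschetz formula and the existence of transverse spheres, this module contains every $R_i$. Hence it contains $y$.

\smallskip
{\it Step 1.} Start from $S^4\times\PP$ with $g=x\circ\zeta$. Let the $\gamma_i$ generate $\pi$. Stabilise so that $F$ contains spheres mapped to $\gamma_ix-x$. The graph of such a sphere is a section mapped to $\gamma_ix$. This is joined to $x$ by a free homotopy whose base point describes $\gamma_i^{\pm1}$. So (a) with $k=0$ makes $\pi_1X\to\pi$ surjective.

{\it Step 2.} Let $r$ be a loop in $F$ killed by $g$, based on a section parallel to a zero section. Choose it to miss the vanishing cycles. It then extends to a family of loops outside a regular disc $\Delta$. The class of this family over $\partial\Delta$ maps to $\pm(g(r)x-x)=0$. By $(*)$ we obtain a map $S^1\times\PP\to X$ over $\PP$. After perturbation it avoids the zeros of $s$ and is an embedding, apart from finitely many double points in regular fibres.

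Near a double point, two arcs cross in a $4$-ball. Over a small disc keep the second arc constant, and let $V$ be its complement in the ball. By $(*)$ the first arc can be rechosen over that disc so as to stay in $V$. The new summands needed here are created along sections disjoint from the family, and are joined to the ball by thin tubes.

The first arc may now have finitely many double points of its own. But $V$ is simply connected, so a loop of embedded arcs in $V$ which contracts through paths also contracts through embedded arcs \cite{Dax,Gab}. These double points can therefore be removed one at a time. We may now apply (a) with $k=1$. After finitely many such steps, $\pi_1X=\pi$.

{\it Step 3.} The cokernel of $\pi_2X\to\pi_2P$ is finitely generated over $\Z[\pi]$. So stabilisations make $\pi_2F\to\ker\epsilon$ surjective. Then $F$ has a $2$-connected map to the homotopy fibre of $\epsilon:P\to K(\Z,2)$. It follows that $U\to M\to P$ lifts to $F$ up to homotopy.

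After more stabilisations the lift can be taken to be a spin embedding. To see this, embed the $0$- and $1$-handles compatibly with the spin structures, and immerse the cores of the $2$-handles. Then use new summands to remove double points and to correct the framings by even integers.

Replace $U\times D^2\subset X$, over a regular disc, by the manifold $W$ of \eqref{eq:W}. All nowhere zero spinors on $U$ are homotopic, so the result is admissible. Its fibre is unchanged, and its bordism class is that of $M\#(S^2\times S^4)$.

{\it Step 4.} The kernel of $\pi_2X\to\pi_2P$ is finitely generated over $\Z[\pi]$, and it comes from $\pi_2F$. Kill it by Lemma 1 and (b). Now $X$ and $M\#(S^2\times S^4)$ are spin bordant over $P$, and both map isomorphically on $\pi_1$ and $\pi_2$. By Kreck's stable classification \cite[Theorem 2]{Kre}, they become diffeomorphic after connected sums with copies of $S^3\times S^3$, compatibly with the maps to $P$.

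Such sums can be made on $X$ within our class. Indeed, (b) applied once more to one of its vanishing cycles is a surgery on a null-homotopic $2$-sphere, and this adds a summand $S^3\times S^3$. We may therefore assume that
\[
X=M\#(S^2\times S^4)\#k(S^3\times S^3).
\]
By general position, the zero sections and one further parallel section can be isotoped into the simply connected summand.

{\it Step 5.} The zeros of a positive spinor on a closed $4$-manifold have total index $\pm(2\chi+3\tau)/4$. Connected sums with a $K3$ surface and with $S^2\times S^2$ change this number by opposite units. So a fibrewise connected sum with one of these two manifolds removes any given zero section. This affects only the simply connected summand, which stays simply connected. \qed

\subsection*{B) Making sections holomorphic}

Fix $X$ as in Theorem A and a product neighbourhood $\R^4\times\PP$ of the section, inside $M_0$.

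\st{Theorem B.} {\it Given a compact smooth family of smooth sections of $X_1$ and $\eta>0$, there is a complex structure on $X_1$ for which $\zeta$ is holomorphic and:
\begin{enumerate}
\item[\rm i)] the family is $\eta$-close, with its first derivatives in the parameters, to a family of holomorphic sections with ample normal bundles;
\item[\rm ii)] after a small fibrewise change of the product neighbourhood, the structure on $X_2$ extends to an almost complex structure $J$ on $X$, of type $\mathbb J_f$ on $H_{10}\times\PP$, with every $N_b$ large.
\end{enumerate}}

We add to the family the sections $\{b\}\times\PP$ with $3/2\le|b|\le11$. Let $V$ be a regular fibre of $\overline{X_1}$. It has handles of index at most $3$. So the Smale--Hirsch--Po\'enaru theorem applies to its immersions into $4$-manifolds, in relative and parametric form \cite{EM}.

\st{Lemma 2.} {\it There are disjoint discs $\Delta_j$ containing the critical values, with closed complement $\Sigma$, and a complex structure on $X_1$ making $\zeta$ holomorphic, such that:
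\begin{enumerate}
\item[\rm i)] over $\Sigma$ there is a holomorphic map $u$ to $\C^2$ which immerses each fibre;
\item[\rm ii)] the complex structure of $T$, with the form $du_1\wedge du_2$ over $\Sigma$, is homotopic to the one defined by the given $SU(2)$-structure;
\item[\rm iii)] after an arbitrarily small change, the given sections are holomorphic near the discs.
\end{enumerate}}

\st{Proof.} Near a critical value we use the model
\[
Y_t=\{xy=(z^2-t)(z^2-1)\},\qquad |t|<1/2.
\]
The smooth part of $Y_0$ is simply connected, because the fundamental group of $\{x\ne0\}=\C^*\times\C$ is generated by a meridian of the line $\{x=0,z=1\}$.

Identify neighbourhoods of the nodes of $X$ and $Y$. The rest of the singular fibre of $\overline{X_1}$ is built on $\R P^3$ with handles of index at most $3$. Its second cohomology surjects on $H^2(\R P^3;\Z)$, because a class of square $-2$ is primitive in the unimodular lattice of $F$. Hence the identification extends to a map into the smooth part of $Y_0$, covered by an isomorphism of $SU(2)$-bundles. Deform it to an immersion and extend it to nearby fibres. This defines the complex structure near the singular fibre.

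Choose $\lambda\in\C$ with $\int_0^1e^{\lambda s^2}ds=0$. Such a $\lambda$ exists, because this entire function has order one and is not an exponential. Put
\[
I_t(z)=\int_0^ze^{\lambda s^2/t}ds,\qquad c_t=\frac{2\pi i}{I_t(1)},\qquad G_t=\frac{e^{c_tI_t}-1}{c_t}.
\]
These are holomorphic near circles $|t|=\varrho$ with $\varrho$ arbitrarily small. The function $G_t$ vanishes at $\pm\sqrt t$ and $\pm1$, so $u=(x,G_t(z)/x)$ is holomorphic on $Y_t$. Moreover
\[
du_1\wedge du_2=e^{c_tI_t+\lambda z^2/t}\,\frac{dx\wedge dz}{x}.
\]
Thus $u$ is an immersion compatible, up to homotopy, with the $SU(2)$-structure.

We now have $SU(2)$-framings of $T$ over these circles. Join the circles by a tree of arcs. The obstruction to extending the framing over an arc lies in $H^3(V;\Z)$. It does not depend on $\varrho$, since $Y_t$ has the homotopy type of a $2$-complex. We remove it by changing the bundle isomorphism on the next singular fibre. This is possible because $H^3(V,R)\to H^3(V)$ is onto for a vanishing cycle $R$.

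What remains of the base is a disc. Over its boundary we have a loop of framings of $V$, that is, a map $V\to\Omega S^3$. The inclusion $S^2\to\Omega S^3$ is $3$-connected, so this map factors up to homotopy through some $c:V\to S^2$.

By Gromov's theorem on totally real immersions \cite{EM}, there is a loop of totally real immersions $S^2\to\C^2$ whose complexified differentials represent $S^2\to\Omega S^3$. Make it real analytic. It extends to a holomorphic family of immersions $Q\to\C^2$, parametrised by an annulus, where $Q$ is a thin complexification of $S^2$. Immerse $V$ in $Q$ in the class of $c$, compatibly with the framings. Over one extra small disc, give $X_1$ the resulting product structure. The family of immersions defines $u$ near the boundary of this disc.

The framing now extends over $\Sigma$. Hence $u$ extends to a smooth fibrewise immersion over $\Sigma$, and we take $(\zeta,u)$ as holomorphic charts there.

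Finally, each disc can be taken arbitrarily small after the complex structure near its centre is fixed. So we can replace the sections, near each centre, by holomorphic ones with the same values at the centre. This gives iii). \qed

\st{Proof of Theorem B.} Put $\infty$ in one of the discs. Let $j$ be the standard antilinear map of $\C^2$ with $j^2=-1$. If $\varphi$ is a rational function with a simple polar divisor $D$, then
\[
v\longmapsto(1+\varphi j)v
\]
extends to a smooth real trivialisation of $\OO(D)^2$, with inverse $(1-\varphi j)/(1+|\varphi|^2)$. This is the pull-back by $\varphi$ of the twistor space of $\R^4$.

Let $\sigma$ belong to the family and put $w=u\circ\sigma$. Choose a finite union of squares $S$ in the interior of $\Sigma$ which contains the supports of all the $w_{\bar\zeta}$. Then
\[
w(\zeta)=w_0(\zeta)+\frac1\pi\int_S\frac{w_{\bar\zeta}(y)}{\zeta-y}\,dA(y),
\]
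with $w_0$ holomorphic. Let the $\zeta_i$ be the points of $\ell\Z[i]$ in $S$. Put $\varepsilon_i=\pm\Lambda\ell^2$, with signs as on a chessboard, and
\[
\varphi=\sum\frac{\varepsilon_i}{\zeta-\zeta_i},\qquad
\tilde w=w_0+\sum\frac{\ell^2w_{\bar\zeta}(\zeta_i)/\pi+\varepsilon_i\,(jw)(\zeta_i)}{\zeta-\zeta_i}.
\]
Fix a large $\Lambda$ and let $\ell\to0$. We claim that, uniformly on $\Sigma$,
\begin{equation}\label{eq:app}
|\tilde w-(1+\varphi j)w|\le(C/\Lambda+o(1))(1+|\varphi|).
\end{equation}
To see this, set aside the term of the lattice point nearest to $\zeta$. The kernel $1/|\zeta-y|$ is integrable. So the remaining Riemann sum tends to the integral, and the remaining alternating sums in $\varphi$ and $\tilde w$ tend to zero, uniformly in $\zeta$. The term set aside contributes $O(\ell^2/|\zeta-\zeta_i|)+o(1)$ to the left side, while $\varphi=\varepsilon_i/(\zeta-\zeta_i)+o(1)$. This proves the claim. Away from $S$ we have $\varphi\to0$ and $\tilde w\to w$.

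Let $\chi(\zeta)$ be $1$ near $S$ and $0$ near $\partial\Sigma$. The map $(1+\chi\varphi j)u$ is a local diffeomorphism from $X_1|_\Sigma$ to $\OO(D)^2$. We pull back the complex structure by it, and keep the old structure over the discs.

Next we match $\tilde w$ with holomorphic sections over the discs. Let $N^0$ be the holomorphic bundle obtained by gluing $\sigma^*T$ over the discs to $\C^2$ over $\Sigma$ by $du$. Holomorphic sections near $\sigma$ over the discs form a Banach manifold. We allow them to vary, and we allow a holomorphic function on $\Sigma$ to be added to $\tilde w$. The linearised matching equation on $\partial\Sigma$ then has cokernel $H^1(N^0)$.

Choose a finite-dimensional space of smooth densities supported in $S$ which spans these cokernels for all $\sigma$. Allow such a density to be added to $w_{\bar\zeta}$ in the formula for $\tilde w$. The linearisation is now onto, uniformly for small $\ell$, and the mismatch is $o(1)$. The implicit function theorem gives an $o(1)$ correction, smooth in the parameters, which preserves \eqref{eq:app}.

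Dividing \eqref{eq:app} by $1+\varphi j$ shows that the corrected section lifts to a holomorphic section of $X_1$ within $C/\Lambda+o(1)$ of $\sigma$. The formula for $\tilde w$ is real linear in $w$, so the same holds for derivatives in the parameters. The normal bundle is $N'(D)$, where $N'$ is a small deformation of $N^0$. The splitting types of the $N'$ stay in a finite set, while $\deg D\to\infty$. So the normal bundles are large. This proves i).

For ii), the approximations of the sections $\{b\}\times\PP$ give a new product structure, in which the complex structure is of type $\mathbb J_f$. It suffices to extend over the ball the bundles $N_b$ and the real linear maps $\R^4\to H^0(N_b)$, keeping them bijective on each fibre.

By Lemma 2, the untwisted complex structure of $T$ extends over $H_2\times\PP$, and $j$ extends over $H_2\times\Sigma$. Over each disc we can make the extension holomorphic in $\zeta$: shrink the variable $\zeta$ to the centre as $b$ moves inwards, and then extend from the central fibre. Over $\Sigma$, extend the $\db$-operators by a partition of unity. This gives bundles $N_b^0$ for all $b$, before $\ell$ is chosen. The $o(1)$ change of gluing from $N_b^0$ to $N'_b$ is extended by a cutoff.

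Each $v\in\R^4$ is a smooth section of $N^0_b$, holomorphic near the discs. Locally in $b$, trivialise $N_b^0$ over $\Sigma$ and apply the construction above with $w=v$. It gives a holomorphic section of $N'_b(D)$, real linear in $v$, which satisfies \eqref{eq:app} and is close to $v$ over the discs. These conditions are convex, and they hold for the derivatives of the sections already constructed. So we can patch by a partition of unity in $b$. By \eqref{eq:app}, the result is bijective on each fibre. \qed

\subsection*{C) A vanishing theorem}

\st{Theorem C.} {\it In Theorem B one can arrange that $H^2(\mathcal D,\Theta)=0$ for a domain $\mathcal D$ whose boundary is a small perturbation of $\partial X_3$.}

\st{Proof.} {\it Finiteness.} The hypersurface $\partial X_3$ is ruled by holomorphic spheres $C$. Its complex tangent space is $TC\oplus L$, where $L$ is a line subbundle of the normal bundle $N$ of $C$. The Levi form vanishes on $TC$, and its mixed entry is the second fundamental form of $L$.

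That entry cannot vanish along a whole sphere. Otherwise $N/L$ would be a holomorphic quotient of degree zero of an ample bundle. So on each sphere its zero set is a proper closed subset.

Add $\varepsilon\rho$ to the defining function. To first order, the entry on $TC$ becomes $\varepsilon$ times $\rho_{\zeta\bar\zeta}$ plus first-order terms along $C$. On each sphere we can make this positive on the proper closed subset above, and we patch by a partition of unity in $b$. Elsewhere the Levi form stays indefinite. We get a domain $\mathcal D$ whose Levi form has a positive eigenvalue everywhere.

By \cite{AG}, $H^2(\mathcal D,\Theta)$ is finite-dimensional. Also $H^3(\mathcal D,\Theta)=0$, as $\mathcal D$ is not compact. So by Serre duality $H^1_c(\mathcal D,\mathcal E)$ is the dual of $H^2(\mathcal D,\Theta)$.

{\it Reduction to one fibre.} Take now a coordinate for which $\infty$ is a regular value, and let $\mathcal D'\subset\mathcal D$ be the part over $\C$. No fibre of $\mathcal D$ has a compact irreducible component. Hence $H^1_c(\mathcal D',\mathcal E)$ injects into $H^1_c(\mathcal D,\mathcal E)$, and multiplication by $\zeta-\zeta_0$ is injective on it for every $\zeta_0$. A finite-dimensional complex space with an endomorphism having no eigenvalue is zero.

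So let $\psi$ be a closed $\mathcal E$-valued $(0,1)$-form with compact support in $\mathcal D$. It suffices to write $\psi=\db\beta$ near the fibre at infinity, with $\beta=0$ near $\partial\mathcal D$.

{\it Continuation along sections.} The holomorphic sections of $X_1$ with ample normal bundle form a complex manifold. Let $\mathcal G$ be the component containing $C_0=\{b_0\}\times\PP$, where $|b_0|=5/2$. The evaluation map $e:\mathcal G\times\PP\to X_1$ is a submersion, and $H^0(C,\mathcal E)=0$ for $C\in\mathcal G$.

The classes of $\psi$ in $H^1(C,\mathcal E)$ form a holomorphic section of a vector bundle on $\mathcal G$. It vanishes near $C_0$, hence everywhere. Therefore $e^*\psi=\db\beta$ for a unique $\beta$, which vanishes for $C$ near $C_0$.

Locally $\beta$ is a pull-back plus a holomorphic section. So its derivative along the fibres of $e$ is holomorphic. It vanishes on an open set, hence identically. Thus $\beta$ is locally constant on the fibres of $e$, and defines a multivalued primitive of $\psi$.

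{\it The primitive is single-valued.} Here we choose the family of Theorem B. Lift $C_0$ to the universal cover $\tilde X_1$. Let $\mathcal S$ be the space of smooth sections of $\tilde X_1$ homotopic to this lift. They pass through every point other than the nodes. The regular fibres of $\tilde X_1$ are simply connected, and evaluation at a regular value is a fibration. So the elements of $\mathcal S$ through a point of a regular fibre form a connected set.

Let $O$ be a connected relatively compact open set, away from the nodes, containing the lift of $C_0$ and a fundamental domain for the fibre of $\overline{X_2}$ at infinity. Only finitely many translates $\gamma O$ meet $O$.

Cover these translates by finitely many small open sets with connected pairwise intersections. On each, choose smoothly an element of $\mathcal S$ through each point, together with a homotopy to $C_0$. In each intersection, near one point of a regular fibre, join the two choices through sections passing through the same points.

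This is a compact family which depends only on the smooth fibration. Apply Theorem B to it, with slightly larger parameter sets. By the inverse function theorem, the approximating sections can be reparametrised to pass through the same points. They define primitives of $\psi$ on the open sets. On an intersection two of them agree on an open subset, and their difference is holomorphic, so they agree.

Hence $\beta$ is well defined on the union of the $\gamma O$. The difference $\beta\circ\gamma-\beta$ is holomorphic on $O$. It vanishes near $C_0$, because $\mathcal E$ has no sections on the nearby spheres. So it is zero, and $\beta$ descends to a neighbourhood of the fibre at infinity. There it vanishes near $C_0$, and so, by analytic continuation, near $\partial\mathcal D$. \qed

\subsection*{D) Rational plugs}

Let $N\to\PP$ have rank two, with zero section $C$ and a fibre norm $r$. On $N\setminus C$ we use a {\it cylindrical} metric, that is, one invariant under scaling. Nearby almost complex structures are described by $\Theta$-valued $(0,1)$-forms. Estimates include derivatives.

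Let $\mu$ be a closed such form, homogeneous of degree $-2$ under $\C^*$. Let $\chi(r)$ be a cutoff equal to $1$ near $0$, and put $\kappa=\db\chi\wedge\mu$. The compactly supported class of $\kappa$ does not depend on $\chi$. Shrinking $\chi$ shows that, for closed $\mathcal E$-valued $(0,1)$-forms $\psi$,
\begin{equation}\label{eq:charge}
\int\kappa\wedge\psi=\int_C\sigma\,\lrcorner\,\psi,\qquad\text{where }\sigma\in H^0(\det N\otimes TC).
\end{equation}
Here $\sigma$ is the fibrewise residue of the $\partial_\zeta$-component of $\mu$. We call it the {\it charge}.

\st{Theorem D.} {\it For each $k\ge0$ there is $a(k)\ge1$ with the following property. If $N=\OO(a)\oplus\OO(a+k)$ and $a\ge a(k)$, there is a simply connected complex threefold $\mathcal P$, diffeomorphic outside a compact set to the end of $N$, such that:
\begin{enumerate}
\item[\rm i)] its structure on the end is $\mu_2+O(r^{-3})$, where $\mu_2$ is closed, homogeneous of degree $-2$ and of nonzero charge;
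\item[\rm ii)] in cylindrical H\"older spaces of forms which are $O(r^{-3/2})$, there are bounded operators $K$, gaining one derivative, with $E=\db KE+K\db E$ for all $\Theta$-valued $(0,2)$-forms $E$;
\item[\rm iii)] $\mathcal P$ deforms smoothly along with any small deformation of $N$.
\end{enumerate}}

We call $\mathcal P$ a {\it plug}. The group $SL_2(\C)$ acts on $N$, and it acts irreducibly on $H^0(\det N\otimes TC)$. So the charges of plugs span this space.

\st{Proof.} We take $\mathcal P=Y\setminus D$, where $Y$ is a smooth compact threefold and $D$ is a ruled surface whose normal bundle $\mathcal N$ has degree one on the rulings. Then $(D,\mathcal N)=(\mathbb P(N),\OO(1))$ for a unique bundle $N$, and $\mathcal N\setminus D=N\setminus C$.

Start with the quadric threefold and a smooth hyperplane section, for which $N=\OO(-1)^2$. We use two modifications.

The first is to blow up a ruling of $D$. It replaces $N$ by $N(1)$.

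The second is to blow up a point $p\in D$, and then the exceptional curve $e$ of the proper transform of $D$. The normal bundle becomes $\mathcal N(-2e)$. So the proper transform of the ruling through $p$ has normal bundle $\OO(-1)^2$ in the threefold, and we flop it. Then $D$ is replaced by its elementary transform at $p$, and its normal bundle again has degree one on the rulings.

Apply the second modification at $k$ points of a horizontal section, and then the first one repeatedly. This yields $\OO(a)\oplus\OO(a+k)$ for all sufficiently large $a$. Moving the $k$ points along their rulings spans $H^1(\OO(-k))=H^1({\rm End}\,N)=H^1(TD)$, which gives iii).

The threefold $Y$ is simply connected. A general deformation of a ruling is a sphere meeting $D$ transversally once. Hence $\mathcal P$ is simply connected.

Put $\mathcal T=\Theta_Y(-\log D)$. On the quadric $H^2(\mathcal T)=0$, since $H^2(\Theta_Y(-D))=0$ by Nakano's theorem and $H^2(TD)=0$. If a smooth $S\subset D$ is blown up, the new $\mathcal T$ has no higher direct images, and its direct image is $\ker(\mathcal T\to N_{S/D})$. For points, rulings and $(-1)$-curves we have $H^1(N_{S/D})=0$. So the vanishing persists. A flop is such a blow-up followed by a blow-down to a curve transverse to $D$, and under the blow-down $H^2(\mathcal T)$ passes to a quotient. Thus $H^2(\mathcal T)=0$ at the end.

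By iii), $H^1(\mathcal T)$ surjects on $H^1(\mathcal T|_D)=H^1(TD)$. Hence $H^2(\mathcal T(-D))=0$. On $D$ there is an exact sequence
\[
0\to N\otimes\mathcal N\to\mathcal T|_D\to T\PP\to0,
\]
which gives $H^1(\mathcal T(-D)|_D)=H^1(\PP,N)=0$. Therefore $H^2(\mathcal T(-2D))=0$. Also $H^3(\mathcal T(-2D))=0$, because the Serre dual bundle is negative on the rulings and on their deformations.

For i), choose a tubular neighbourhood of $D$ whose normal discs are holomorphic. The complex structure is then a power series $\mu_1+\mu_2+\cdots$ in the normal coordinate, where $\mu_l$ is a $(0,1)$-form on $D$ with values in $\mathcal T(-lD)|_D$. The closed form $\mu_1$ is exact, and a change of the discs removes it. Then $\mu_2$ is closed.

The charge is computed locally over $\PP$, so we may compute it on the affine quadric $\{u_1v_2-u_2v_1=1\}$. In the coordinates $u$ and $\zeta=\langle v,u\rangle/|u|^2$, local holomorphic coordinates are $u_1$, $u_2$ and
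\[
v_1/u_1=\zeta-\bar u_2/(u_1|u|^2).
\]
So $\mu_2$ is a nonzero multiple of the Bochner--Martinelli form times $\partial_\zeta$, and the charge is nonzero.

For ii), consider the sheaves on $Y$ of forms $E$ such that $r^{3/2}E$ and $r^{3/2}\db E$ are square integrable for the cylindrical metric. They form a fine resolution of $\mathcal T(-2D)$. Indeed, near $D$ the end is a polydisc times a half-cylinder. On the half-cylinder one solves $\db$ by Fourier series, with uniform bounds because $3/2\notin\Z$.

So the weighted $L^2$ cohomology vanishes in degrees $2$ and $3$, and the weighted Laplacian is invertible in these degrees. It is elliptic and asymptotically translation invariant. By the standard theory of cylindrical ends \cite{LM,MP}, it is then invertible on the weighted H\"older spaces too. Take $K=\db^*\Delta^{-1}$. \qed

\subsection*{E) Cancelling the Nijenhuis tensor}

\st{Theorem E.} {\it Let $(X,J)$ be given by Theorems B and C. One can replace neighbourhoods of finitely many disjoint sections of $H_8\times\PP$ by plugs so that the resulting closed manifold admits a complex structure.}

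\st{Proof of Theorem 1.} The sections lie in the summand $M_0$, and the plugs are simply connected. So the resulting manifold is $M\#M'$ with $M'$ simply connected. \qed

\medskip
Let $h>0$ be small. On $H_9\times\PP$ use the metric $h^{-2}g_{\R^4}+g_{\PP}$. On sets of bounded diameter, $J$ is then $O(h)$-close to a frozen model. Extend the metric to $X$ so that it is comparable to a fixed one up to powers of $h$. The symbol $o(1)$ refers to $h\to0$, and constants do not depend on $h$.

Put $\theta=1/20$ and $\delta=h^\tau$. Here $\tau\ge9/10$ is a fixed smooth function of $|b|$, equal to $9/10$ on $H_4\times\PP$ and to a large constant $m$ on $X_5$. On sets of bounded diameter, $\delta$ is constant up to a factor $1+o(1)$. With H\"older norms taken on unit balls, we put
\[
\|\mu\|=\sup\delta^{\theta-1}|\mu|_{2,\alpha},\qquad \|E\|=\sup\delta^{-1}|E|_{1,\alpha}
\]
for $\Theta$-valued $(0,1)$-forms $\mu$ and $(0,2)$-forms $E$. For $(0,3)$-forms we use the $C^{0,\alpha}$ norm, with weight $\delta^{-1}$ on $H_8\times\PP$ and $\delta^{-1-\theta}$ on $X_8$.

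By Theorem C and the open mapping theorem, $\db$ can be solved on $\mathcal D$ in degrees $2$ and $3$, with interior estimates. In our metric these lose a factor $h^{-c}$, where $c$ is fixed. We take $m\theta>2c$.

\st{Lemma 3.} {\it On $H_9\times\PP$, or on a frozen model, every compactly supported $(0,3)$-form $G$ equals $\db v$. The support of $v$ lies within any fixed distance of the union of the spheres $\{b\}\times\PP$ meeting that of $G$. Locally uniformly, $|v|_{1,\alpha}\le C|G|_{0,\alpha}$.}

\st{Proof.} A properly supported parametrix reduces us to the case where $G$ is bounded with all derivatives. Seek $v$ without a $d\bar\zeta$ term. Then $\db v=G$ is an equation along each sphere separately. Up to $O(h)$ it is the $\db$-equation for $\det N_b\otimes(N_b\oplus T\PP)$, and this bundle has no $H^1$. \qed

\st{Lemma 4.} {\it In a frozen model let $\mathcal B$ be the product of an open ball with $\PP$. Take the forms $\kappa$ of all plugs, translated to all holomorphic sections contained in $\mathcal B$, and the forms $\db\mu$ with $\mu$ compactly supported in $\mathcal B$. They span a dense subspace of the smooth closed $(0,2)$-forms compactly supported in $\mathcal B$.}

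\st{Proof.} A current $\psi$ annihilating this span is closed. By the Hahn--Banach theorem it suffices to show that it is exact. Within its class we may take it smooth.

By \eqref{eq:charge}, $\psi$ annihilates the currents $\sigma\partial_\zeta[C]$ for all sections $C$ and all charges $\sigma$. So it annihilates their Lie derivatives by translations $v\in H^0(N)$. For $v\in H^0(N(-1))$ and $\sigma\in H^0(\det N\otimes TC(-1))$ we have
\[
L_{\zeta v}(\sigma\partial_\zeta[C])-L_v(\zeta\sigma\partial_\zeta[C])=-\sigma v[C].
\]
The products $\sigma v$ span $H^0(\det N\otimes N)$. By Serre duality on $C$, the class of $\psi$ in $H^1(C,\mathcal E)$ is therefore zero.

As in section C, $e^*\psi=\db\beta$ on the universal section. Along $C$, the relative tangent bundle of $e$ is $\ker(H^0(N)\otimes\OO\to N)$, which is a sum of copies of $\OO(-1)$. Since $H^0(C,\mathcal E(1))=0$, the relative derivative of $\beta$ vanishes. Restricting $\beta$ to the constant sections, which foliate $\mathcal B$, gives a primitive of $\psi$. \qed

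\st{Proposition 1.} {\it After an $O(h)$ change of $J$ over $H_{5/2}$, there are uniformly separated holomorphic sections $C_j\subset H_8\times\PP$, near which $J$ is integrable, and plugs for their normal bundles, with forms $\kappa_j$, such that the following holds. Put $\delta_j=\max_{C_j}\delta$ and $\|z\|=\sup|z_j|/\delta_j$. For every $\eta>0$, all small $h$ and every $E$, there are $\mu$ and $z$ with
\begin{gather}
\Big\|E-\db\mu-\sum z_j\kappa_j\Big\|\le\eta\|E\|+C\|\db E\|,\label{eq:lin}\\
\|z\|\le C_0\|E\|+C\|\db E\|,\qquad \|\mu\|=o(1)(\|E\|+\|\db E\|).\notag
\end{gather}
The constant $C_0$ depends neither on $\eta$ nor on the cutoffs defining the $\kappa_j$.}

\st{Proof.} {\it The outer part.} Let $\chi_0$ be a fixed function of $|b|$, equal to $0$ on $H_6$ and $1$ on $X_7$. Its derivative is $O(h)$, so $\|\db(\chi_0E)\|\le C\|\db E\|+o(1)\|E\|$.

Subtract from $\chi_0E$ a form obeying the same bound, so as to make it closed on $\mathcal D$. For this use Lemma 3 over $H_{17/2}$, and the solution on $\mathcal D$ for the rest, where the extra factor $\delta^\theta$ absorbs the loss. Solve $\db$ for the closed form on $\mathcal D$, and cut off the solution in $X_{7/2}\setminus X_4$.

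The solution has size $h^{m-c}$ relative to the data, which is $o(\delta^{1-\theta})$. The cutoff error is $o(1)$ in our norm, because $\delta=h^{9/10}$ where it occurs.

{\it The inner part.} Split $(1-\chi_0)E$ by a partition of unity on $\R^4$. Take it subordinate to balls of radius $L$ in the rescaled metric, with derivatives $O(1/L)$ and overlap bounded independently of $L$. By Lemma 3, each piece is closed for the frozen model up to an error
\[
(C/L+o(1))\|E\|+C\|\db E\|.
\]
Fix $L$ large. By a parametrix, a closed piece is $\db$ of a bounded compactly supported form, plus a smooth closed form lying in a compact set. By Lemma 4, finitely many of the $\kappa$, with bounded coefficients, and bounded exact forms approximate this compact set as closely as we wish.

By Theorem D iii), the same data, slightly deformed, work for nearby frozen models. So finitely many sets of data suffice for all the balls.

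Each ball thus uses a bounded number of sections. Two real surfaces in a $6$-manifold are generically disjoint, so small translations separate all these sections uniformly. Where $J$ is integrable, move each section by $O(h)$ to a holomorphic one, using $H^1(N)=0$. Elsewhere, change $J$ by $O(h)$ so that it equals the frozen model near the section.

This proves the estimates with $\eta=1/2$. The inner part of $\mu$ is $O(\delta)$, hence $o(1)$ in norm. We have $\db\kappa_j=O(h)$, and $\db^2$ is $O(h)$ and supported over $H_{5/2}$. So the remainder $R$ satisfies $\|\db R\|\le C\|\db E\|+o(1)\|E\|$.

Iterating finitely often gives any $\eta$, and $C_0$ is the sum of a geometric series. A change of cutoff alters $\kappa_j$ by an exact form, up to $O(h)$, so it affects only $\mu$. \qed

\st{Proof of Theorem E.} {\it Choice of sizes.} A plug cannot have size zero, so we first find nonzero coefficients which nearly balance. Give each $C_j$ a twin $C'_j$, at a small fixed distance, with the same plug up to $O(h)$. In a frozen model, $\kappa_j-\kappa_j'$ is cohomologous with compact support to a form which tends to zero with the distance. So we can arrange that
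\[
\sum\delta_j(\kappa_j-\kappa'_j)=\db\mu+E,\qquad\|E\|\le\frac1{4C_0},\qquad \|\mu\|+\|\db E\|=o(1).
\]
Apply Proposition 1 to $E$, and from now on include the twins among the $C_j$. For any $\eta_0>0$ and small $h$, we obtain numbers $q^0_j$ and a form $\mu^0$ with
\begin{equation}\label{eq:bal}
\tfrac12\delta_j\le|q_j^0|\le2\delta_j,\qquad\|\mu^0\|=o(1),\qquad\Big\|\db\mu^0+\sum q_j^0\kappa_j\Big\|\le\eta_0.
\end{equation}

{\it Gluing.} Take disjoint tubes of fixed radius around the $C_j$, and identify them with tubes in the normal bundles, holomorphically on the fibres. In cylindrical norms, $J$ differs from the linear structure by a form $\mu_J=O(hr)$.

For $q$ near $q^0$, insert along $C_j$ its plug scaled by $t_j$, where $t_j^2=q_j$. The structure of the scaled plug is $\mu_{\mathcal P}=q_j\mu_2+O(|t_j|^3r^{-3})$. Define $J_q$ on the tube by
\[
\chi(r)\,\mu_{\mathcal P}+\chi'(r/|t_j|)\,\mu_J.
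\]
Here $\chi$ is the cutoff defining $\kappa_j$, and $\chi'$ is $0$ on a compact part of the plug and $1$ further out.

Identify the manifolds for different $q$ by diffeomorphisms which are the identity where $r\gg|t_j|$. Changing $q_j$ by $z_j$ then changes $J_q$ by $O(|z_j|r^{-2})$. We extend $r$ by a multiple of $|t_j|$ over the compact part of each plug, so that $r\ge c'\delta^{1/2}$.

On the tubes we now use cylindrical norms, with these weights:
\[
\delta r^{-3/2}\ \text{ in degrees $2$ and $3$},\qquad \delta r^{-3/2}+\delta^{1-\theta}r^{-1}\ \text{ in degree }1.
\]
Let $\mathsf N(\mu,q)$ be the Nijenhuis tensor of the deformation $\mu$ of $J_q$, normalised to have linear term $\db\mu$. Then
\[
\Big\|\mathsf N(0,q)-\sum q_j\kappa_j\Big\|=o(1).
\]
Indeed, the tensor of $J$ is $O(h)$ and is supported where $\delta=h^{9/10}$. The interaction of $\mu_J$ with the plug is $O(h\delta/r)$. The other terms produced by $\chi$ are $O(\delta^{3/2})$.

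A bounded form on $X$ is $O(r^{-1})$ in cylindrical norms. We transplant it to the glued manifold by multiplying by $\chi'$. For a $(0,1)$-form of norm one, this commutes with $\db$ up to
\[
O(\delta^{1-\theta}r^{-1}|t_j|^2r^{-2})=O(\delta^{1/4-\theta})\,\delta r^{-3/2},
\]
which is $o(1)$ in norm. In particular \eqref{eq:bal} gives $\|\mathsf N(\mu^0,q^0)\|\le C\eta_0+o(1)$.

{\it The linear problem.} We claim that \eqref{eq:lin} holds on the glued manifold, for the operator $\db$ of $J_{q^0}$, with $\|\mu\|+\|z\|\le C(\|E\|+\|\db E\|)$.

In each tube multiply $E$ by a cutoff $\chi_1$ of fixed radius, supported where $\chi=1$. Translate the frozen model so that $C_j$ becomes its zero section. Shells around $C_j$ are then unions of constant sections. So Lemma 3 solves $\db v=\db\chi_1\wedge E$ with $v$ supported in a shell.

The form $E'=\chi_1E-v$ lives on the plug, and $\|\db E'\|\le C\|\db E\|+o(1)\|E\|$. Let $\chi_2$ be a smaller cutoff, supported where $E'=E$. By Theorem D ii), up to an error with that same bound,
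\[
E-\db(\chi_2KE')=(1-\chi_2)E-\db\chi_2\wedge KE'.
\]
The right side vanishes near the plugs, so it is a form on $X$. Its norm is at most $C\|E\|$, and its $\db$ is at most $C\|\db E\|+o(1)\|E\|$. Apply Proposition 1 to it with $\eta$ small enough, and transplant. This proves the claim.

{\it The nonlinear problem.} Suppose that $\|\mu\|$, $\|\mu'\|$, $\|q-q^0\|$ and $\|z\|$ are at most a small number $\varepsilon$. Then
\begin{equation}\label{eq:nl}
\Big\|\mathsf N(\mu+\mu',q+z)-\mathsf N(\mu,q)-\db\mu'-\sum z_j\kappa_j\Big\|\le(C\varepsilon+o(1))(\|\mu'\|+\|z\|).
\end{equation}
To check this, use $r\ge c'\delta^{1/2}$. The square of the weight in degree one is $o(1)\,\delta r^{-3/2}$, which bounds the quadratic terms. Its product with $\delta r^{-2}$ is $O(\delta r^{-3/2})$, which bounds the terms involving both $\mu$ and a change of $q$. The three error terms of $\mathsf N(0,q)$ obey the same bounds after applying $q_j\partial/\partial q_j$. On $X_8$, powers of $h$ are absorbed by the choice of $m$.

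By the Jacobi identity, the Nijenhuis tensor of any almost complex structure is closed for the $\db$-operator of that structure. Comparing this operator with that of $J_{q^0}$ gives
\begin{equation}\label{eq:bi}
\|\db\,\mathsf N(\mu,q)\|\le(C\varepsilon+o(1))\|\mathsf N(\mu,q)\|.
\end{equation}

Fix $\eta=1/4$ in the linear problem. Then choose $\varepsilon$, $\eta_0$ and $h$ small, in this order. Given $(\mu,q)$, solve the linear problem with $E=-\mathsf N(\mu,q)$ and add the solution to $(\mu,q)$. By \eqref{eq:lin}, \eqref{eq:nl} and \eqref{eq:bi}, this at least halves $\|\mathsf N\|$. The correction has norm at most $C\|\mathsf N\|$.

Starting from $(\mu^0,q^0)$, the iteration therefore stays in the $\varepsilon$-ball and converges. The limit is a $C^{2,\alpha}$ almost complex structure with zero Nijenhuis tensor. It is integrable by the Newlander--Nirenberg theorem in the form of \cite{NW}. \qed

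\subsection*{F) Examples}

\st{Corollary 1.} {\it Each of the following becomes a complex manifold after connected sum with a simply connected manifold:
\begin{enumerate}
\item[\rm i)] the twistor space of any closed oriented Riemannian $4$-manifold, with no curvature condition;
\item[\rm ii)] any connected sum of products of two closed oriented $3$-manifolds, for instance $T^6\#T^6$;
\item[\rm iii)] a suitable finite cover of any closed real hyperbolic $6$-manifold.
\end{enumerate}}

\st{Proof.} All of them are spin. In i), the class $c_1(\mathbb J_{Id})$ is twice that of the vertical tangent bundle. In ii), oriented $3$-manifolds are parallelisable. In iii), some finite cover is stably parallelisable \cite{Sul}. \qed

\end{document}
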